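\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{Law of Large Numbers for Random Walks with Drift\\
in Bounded Random Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the random walk with constant drift in a bounded i.i.d.\ potential
on $\Z^d$ has a deterministic quenched velocity throughout its ballistic phase.
This holds in every dimension, at every strength of the disorder and for every
marginal law, including Bernoulli laws. It follows that the quenched Lyapunov
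norms with positive mass are strictly convex and differentiable in the mass.
\end{abstract}

\section{Introduction}

Let $(S(n))_{n\ge0}$ be the simple random walk on $\Z^d$, $d\ge2$, with $S(0)=0$,
law $P$ and expectation $E$. On the environment we make one assumption:
\begin{enumerate}
\item[B)] Under $\PP$, the variables $(V_x)_{x\in\Z^d}$ are i.i.d., not constant,
and take values in a bounded interval $[0,M]$, with $\operatorname{ess\,inf}V_x=0$.
\end{enumerate}
With $\Psi(n)=\sum_{m=1}^nV_{S(m)}$, the quenched path measure with drift
$h\in\R^d$ is given by
\[
\frac{dQ^h_n}{dP}=\frac1{Z^h_n}\exp\big(h\cdot S(n)-\Psi(n)\big).
\]
The basic example is that of soft Bernoulli obstacles, where $V_x\in\{0,M\}$.

Building on \citet{Szn} and \citet{Zer}, \citet{Flu} proved a large deviation
principle for $S(n)/n$ and located the transition between a sub-ballistic and a
ballistic phase. In the latter, $S(n)/n$ concentrates on a compact set $M_h$ that
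avoids the origin. This leaves open whether the walk has a velocity, that is,
whether $M_h$ is a single point.

For the annealed walk, the law of large numbers is due to \citet{IV08}, and the
existence of crossing velocities to \citet{KM}. For the quenched walk, the
published answers concern weak disorder in dimensions $d\ge4$, where quenched and
annealed exponents agree \citep{Flu08,Zyg09,IV12}. In strong disorder, which
occurs for arbitrarily weak potentials in dimensions two and three \citep{Zyg13},
that comparison is not available; see the survey \citet{IVs}.

The question contains the strict convexity problem for a random limit shape.
In first-passage percolation, that problem was recently solved for the planar
exponential model by \citet{OAI}. The differentiability part of that work was
carried over to the planar corner growth model with general weights by
\citet{JRS}. We use neither paper. Besides the direction of the walk we must also
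control its speed, which the shape at a fixed mass does not record.

We show that $M_h$ is a single point for every ballistic drift. The results are
stated in Section~\ref{s:main}. Section~\ref{s:part} gives two inequalities for
partition functions, and Section~\ref{s:frac} reduces the problem to strong
disorder. Sections~\ref{s:cell}--\ref{s:scale} construct favorable regions and
place them on the path of the walk. Section~\ref{s:final} completes the proofs.

\section{Main results}\label{s:main}

Let $H(x)$ be the hitting time of $x$, and put
\[
a_\lambda(x)=-\log E\big[e^{-\lambda H(x)-\Psi(H(x))};\,H(x)<\infty\big].
\]
We use the following results of \citet{Zer} and \citet{Flu}.
\begin{enumerate}
\item[i)] There are norms $\alpha_\lambda$, concave and increasing in
$\lambda\ge0$, with $a_\lambda(x)/\alpha_\lambda(x)\to1$ as $|x|\to\infty$,
almost surely and in $L^1$.
\item[ii)] Almost surely, $n^{-1}\log Z^h_n\to\Lambda(h)$ for all $h$. Let
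$\alpha^*_\lambda$ be the dual norm. If $\alpha^*_0(h)\le1$, then $\Lambda(h)=0$.
Otherwise $\Lambda(h)$ is the unique $\lambda>0$ with $\alpha^*_\lambda(h)=1$, and
$h$ is called \emph{ballistic}.
\item[iii)] The same statements hold for the annealed quantities
$-\log\E e^{-a_\lambda(x)}$ and $\E Z^h_n$, with norms $\beta_\lambda$.
\end{enumerate}

Fix $e\in\R^d$ and a bounded measurable function $\varphi$ on $[0,M]$. For a path
$\gamma=(\gamma_0,\dots,\gamma_n)$ let
\[
F(\gamma)=e\cdot(\gamma_n-\gamma_0)+\sum_{m=1}^n\varphi(V_{\gamma_m}).
\]
By ii), applied to $V-s\varphi(V)$ minus its essential infimum, the limit
\[
\lambda_s=\lim_{n\to\infty}\frac1n\log
E\exp\big(h\cdot S(n)-\Psi(n)+sF(S(0),\dots,S(n))\big)
\]
exists almost surely for small $|s|$. It is deterministic and convex in $s$.

\begin{theorem}[Absence of phase coexistence]\label{t:main}
Assume B), and let $h$ be ballistic. For all $e$ and $\varphi$, the function
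$s\mapsto\lambda_s$ is differentiable at $s=0$.
\end{theorem}

\begin{theorem}[Law of large numbers]\label{t:lln}
Assume B).
\begin{enumerate}
\item[a)] $\Lambda$ is continuously differentiable on the set of ballistic
drifts. Almost surely, for every ballistic $h$,
\[
S(n)/n\to\nabla\Lambda(h)\neq0\quad\text{in $Q^h_n$ probability.}
\]
\item[b)] For every ballistic $h$ and every $\varphi$, almost surely,
$n^{-1}\sum_{m\le n}\varphi(V_{S(m)})$ converges in $Q^h_n$ probability to a
deterministic limit.
\end{enumerate}
In both cases, deviations of fixed size have exponentially small probability.
\end{theorem}

\begin{corollary}[Lyapunov norms and crossing velocities]\label{c:norm}
Assume B), and let $\lambda>0$ and $x\ne0$.
\begin{enumerate}
\item[a)] The unit ball of $\alpha_\lambda$ is strictly convex.
\item[b)] The derivative $\partial_\lambda\alpha_\lambda(x)$ exists. If
$x_k/k\to x$, then almost surely $H(x_k)/k\to\partial_\lambda\alpha_\lambda(x)$ in
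probability under the crossing measure, whose density is proportional to
$e^{-\lambda H(x_k)-\Psi(H(x_k))}1_{\{H(x_k)<\infty\}}$.
\end{enumerate}
\end{corollary}

No regularity of the law of $V_x$ is needed. Its boundedness is used throughout,
so hard traps are not covered. Critical drifts are not covered either.

Here is the idea of the proof. A corner of $\lambda_s$ produces two kinds of long
paths, with different averages of $F$ on almost every long stretch. We insert the
same slab, containing two favorable regions, into an environment of each kind.
Both paths must use both regions, and they meet in each. Exchanging their pieces
between the meetings creates a stretch of the wrong kind. This is a contradiction
if the favorable regions have probability bounded away from zero. The main work is
to find scales at which they do.

\section{Partition functions}\label{s:part}

Fix a ballistic $h$, and write $\lambda=\Lambda(h)$, $\alpha=\alpha_\lambda$ and
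$\bar h=\|h\|_\infty$. Then $|h\cdot x|\le\alpha(x)$, with equality in some
direction. We write $|x|$ for the $1$-norm and call $h\cdot x$ the \emph{level} of
$x$. The \emph{rise} of a path is its final level minus its initial level.
Constants $c,C$ depend only on the model and on $F$. For a random variable $X$,
let
\[
[X]_\theta=\theta^{-1}\log\E e^{\theta X}.
\]

The weight of a path of length $n$, and the two-point function, are
\[
W(\gamma)=(2d)^{-n}e^{h\cdot(\gamma_n-\gamma_0)-\lambda n-\sum_{m=0}^nV_{\gamma_m}},
\quad
w(x,y)=\log\Big((1-e^{-\lambda})\sum_{\gamma:x\to y}W(\gamma)\Big).
\]
We write $w^D$ if the paths are confined to $D$. Weights multiply under
concatenation, up to a bounded factor per junction. Paths from a given point with
length $n$ and rise at most $u$ have total weight at most $e^{u-\lambda n}$. We have
\begin{equation}\label{e:basic}
\begin{gathered}
-C(|y-x|+1)\le w(x,y)\le h\cdot(y-x)-\lambda|y-x|,\\
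w(x,z)\ge w(x,y)+w(y,z),
\end{gathered}
\end{equation}
where the second line follows by splitting at the first visit to $y$. By i),
superadditivity and Harris' inequality,
\begin{equation}\label{e:shape}
\begin{gathered}
h\cdot x-\alpha(x)-o(|x|)\le\E w(0,x)\le h\cdot x-\alpha(x),\\
[w(0,nx)]_\theta\ge n[w(0,x)]_\theta\quad(\theta>0).
\end{gathered}
\end{equation}

Put $\phi_s(\gamma)=sF(\gamma)-(\lambda_s-\lambda)n$ and $W^{(s)}=We^{\phi_s}$. Up
to a bounded factor, $W^{(s)}$ is the weight of a model of the same type at its own
free energy. For small $|s|$ it therefore satisfies the analogous estimates, with
uniform constants. Levels always refer to $h$, so in the upper bounds $\lambda$ is
then replaced by $\lambda/2$. Let $\mu_-\le\mu_+$ be the one-sided derivatives of
$\lambda_s$ at zero, and let $f_\pm(\gamma)=F(\gamma)-\mu_\pm n$. For $s>0$,
\begin{equation}\label{e:f}
\phi_s=s\,(f_+-\delta(s)n)\ \text{ with }\delta(s)\downarrow0\text{ as }s\downarrow0,
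\qquad f_--f_+=(\mu_+-\mu_-)n .
\end{equation}

Our first lemma replaces two facts on convex functions of Gaussian vectors, due to
\citet{PV} and \citet{Chen}. The coupling in its proof goes back to \citet{Mar}.

\begin{lemma}\label{l:amp}
Let $X=\log\sum_{x,y}c_{x,y}e^{w^D(x,y)}$ be bounded, where the $c_{x,y}\ge0$ are
deterministic. For $0<\theta'\le1$ and $0<|\theta|\le c\theta'$,
\[
\big|[X]_\theta-\E X\big|\le C\,\frac{|\theta|}{\theta'}\,\big([X]_{\theta'}-\E X\big).
\]
\end{lemma}

\begin{proof}
By monotone convergence we may take $D$ finite, and we enumerate its sites. The
function $X$ is convex and decreasing in $V$. As a function of $V_i=v$ alone, $e^X$
equals $Z_0+Z_1/(e^v-\varrho)$ with $Z_0,Z_1\ge0$ and $0\le\varrho\le e^{-\lambda}$.
Hence $\pi_i=-\partial X/\partial V_i$ is at most $C$, and changing $V_i$ within
$[0,M]$ changes $e^X$ and $\pi_i$ by bounded factors.

Let $\mu$ be the law of $V_0$, and let $\mathbb Q$ be proportional to
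$e^{\theta X}\PP$. Let $\rho_i$ be the $\mu$-density of $V_i$ under $\mathbb Q$,
given the earlier variables. By the above, $c\le\rho_i\le C$, the function $\rho_i$
is monotone, and $c\xi_i\le|\rho_i'|\le\xi_i$ on $[0,M]$. Here $\xi_i\le C|\theta|$
depends on the earlier variables only. As $\mu$ is not a point mass, the relative
entropy $\mathcal H$ of $\mathbb Q$ is at least $c\,\E_{\mathbb Q}\sum_i\xi_i^2$.
Moreover,
\[
\Gamma:=|\E_{\mathbb Q}X-\E X|=\big|[X]_\theta-\E X\big|+\mathcal H/|\theta| .
\]

Couple $V^1\sim\mathbb Q$ and $V^0\sim\PP$ site by site by maximal couplings, with
filtration $(\mathcal F_i)$. Given $\mathcal F_{i-1}$, they differ at $i$ with
probability at most $M\xi_i$. Let $\bar V=V^1$ if $\theta>0$, and $\bar V=V^0$
otherwise. In both cases $\E[\pi_i(\bar V)|\mathcal F_i]$ is within a bounded factor
of $\bar\pi_i=\E[\pi_i(\bar V)|\mathcal F_{i-1}]$. Convexity at $\bar V$ gives
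$\Gamma\le C\,\E\sum_i\xi_i\bar\pi_i$.

Let $K=c_1\theta'/|\theta|\ge1$, with $c_1$ so small that $K\xi_i\le1$. Form $V'$
from $\bar V$ as follows: with probability $K\xi_i$, replace $\bar V_i$ by its
minimum with an independent sample from $\mu$. Convexity at $\bar V$ now gives
\[
\E X(V')\ge\E X(\bar V)+cK\,\E\sum_i\xi_i\bar\pi_i\ge\E X+cK\Gamma .
\]
Given all earlier variables, the density of $V_i'$ is within $CK\xi_i$ of one. So
the law of $V'$ has relative entropy at most $CK^2\mathcal H\le CK^2|\theta|\Gamma$.
The entropy inequality yields $[X]_{\theta'}-\E X\ge(c-Cc_1)K\Gamma$. Take $c_1$
small.
\end{proof}

The second lemma is a form of the inequality of \citet{BK} for partition
functions. For paths $\gamma^1,\dots,\gamma^k$, let $\mathrm{ov}$ be their total
number of visits to sites that belong to at least two of them.

\begin{lemma}\label{l:split}
Let $W_1,\dots,W_k$ be the weights in independent copies of $V$. For
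$0<\theta\le1$ and deterministic coefficients $c_\gamma\ge0$, indexed by $k$-tuples
of paths,
\[
\E\Big(\sum_\gamma c_\gamma e^{-M\,\mathrm{ov}}\prod_iW(\gamma^i)\Big)^\theta
\le\E\Big(\sum_\gamma c_\gamma\prod_iW_i(\gamma^i)\Big)^\theta .
\]
If the potential is frozen outside a set $Q$, the same holds with only the sites of
$Q$ counted in $\mathrm{ov}$.
\end{lemma}

\begin{proof}
It suffices to treat finite sums, and to split one site $x$ at a time. In tuples
that share $x$, replace the factor at $x$ by $e^{-M}$ per visit. This lies between
the factors on the left and on the right. The sum is now $a+\sum_ib_i(V_x)$, where
the decreasing function $b_i$ collects the tuples in which only $\gamma^i$ visits
$x$. For concave $\psi$, $b\le b'$ and $t\le t'$, we have
$\psi(b+t)+\psi(b'+t')\le\psi(b+t')+\psi(b'+t)$. So giving the $b_i$ independent
arguments, one after the other, does not decrease the $\theta$-moment.
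\end{proof}

We obtain disjoint pieces of a path from the origin as follows. Start with the
level $l=0$. If the path ends at a level $\le l$, stop. Otherwise let $t_0$ be the
time following its last visit to a level $\le l$. Choose a time $t_1\ge t_0$ by
some rule. Let $l'$ be the highest level during $[t_0,t_1]$. The piece from $t_0$
to the next visit of the level $l'$ is a \emph{block}. Repeat with $l'$ in place of
$l$. The pieces before, between and after the blocks are \emph{links}.

Blocks lie in disjoint slabs $\{l<h\cdot x\le l'\}$, and $t_1$ belongs to the link
that follows its block. Links have rise at most $\bar h$. We always discard their
potential, so that a link of length $n$ has weight at most $C(2d)^{-n}e^{-\lambda n}$.

\section{Weak and strong disorder}\label{s:frac}

For $0\le\eps\le1$ and $0<\theta\le1$, define
\begin{gather*}
w_\eps(x,y)=w(x,y)-\eps\,h\cdot(y-x),\\
g(\theta)=\min\{\eps\ge0:\ [w_\eps(0,x)]_\theta\le0\text{ for all }x\}.
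\end{gather*}
The inequality in this definition holds for all $\eps\in[g(\theta),1]$, and $g$ is
nondecreasing. Lemma~\ref{l:amp} with $\theta'=1$, together with
$w(0,x)\le h\cdot x$ and $\E w(0,x)\le0$, gives
\begin{equation}\label{e:gupper}
g(\theta)\le C\theta .
\end{equation}
This section settles the case $g(1)=0$ and shows that otherwise $g$ never vanishes.

A \emph{bridge} is a path with $h\cdot\gamma_0<h\cdot\gamma_m\le h\cdot\gamma_n$ for
$m\ge1$. In its weight we omit the potential at $\gamma_0$. Let $\mathsf B(y)$ be the
total weight of the bridges from $0$ to $y$, and put
\[
\mathcal L_a=\{y:a\le h\cdot y<a+2\bar h\},\qquad
\Sigma_a(\theta)=\sum_{y\in\mathcal L_a}\E\,\mathsf B(y)^\theta .
\]
Let $a\ge\bar h$, $h\cdot x\ge0$ and $k=\lfloor h\cdot x/(a+\bar h)\rfloor$. Split $k$
blocks off a path from $0$ to $x$, taking for $t_1$ the first time from $t_0$ on at
a level $\ge l+a$. With its preceding step, each block is a bridge with
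displacement in $\mathcal L_a$. The rest of the path has rise at most
$a+(k+1)\bar h$. Sum over the ends of the blocks, using independence and the
subadditivity of $t^\theta$. This gives
\begin{equation}\label{e:SL}
\E e^{\theta w(0,x)}\le C_a\big(C\theta^{-d}\Sigma_a(\theta)\big)^k,
\qquad\text{hence}\qquad\Sigma_a(\theta)\ge c\theta^d,
\end{equation}
because by \eqref{e:shape} there is a direction without exponential decay.

\begin{proposition}\label{p:weak}
If $g(1)=0$, then $\lambda_s$ is differentiable at zero.
\end{proposition}

For $\varphi=0$ this also follows from \citet{IV08}.

\begin{proof}
The annealed analogue $\bar\lambda_s$ of $\lambda_s$ is at least $\lambda_s$, with
equality at zero by iii). So it suffices to treat $\bar\lambda_s$. Within this
proof, define $\phi_s$, $\mu_\pm$, $f_\pm$ from $\bar\lambda_s$, and suppose that
$\mu_-<\mu_+$.

Let $\nu_{s,a}$ be the measure $W^{(s)}d\PP$ on bridges from $0$ to $\mathcal L_a$,
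marked with the potential along them. By iii) and the first part of \eqref{e:SL},
its mass is at least $c$. Its mass is also at most $C$. Indeed, the levels at which
a bridge splits into two bridges are at least $\min\{|h_i|:h_i\ne0\}$ apart. So a
concatenation of $m$ of our bridges arises in at most $C^m$ ways. The total mass of
these concatenations is polynomial in $m$, since by iii) and supermultiplicativity
each end point carries mass at most one.

Lengths above $Ca$ are negligible. Choose $s=s(a)\downarrow0$ with $sa\to\infty$ and
$sa\,\delta(2s)\to0$. Then $\phi_{2s}-\phi_s=\phi_s+o(1)$. The mass bounds at $0$,
$s$ and $2s$ and Markov's inequality give $\nu_{s,a}(|\phi_s|\le C)\ge c$. So the
bridges with $f_+=o(a)$ have $\nu_{0,a}$-mass at least $c$. The same holds for $f_-$.

For $0<i<k$, follow a bridge of the first kind with parameter $ia$ by one of the
second kind with parameter $(k-i)a$. This gives $k-1$ sets of bridges, each of mass
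at least $c$, ending in $\mathcal L_{ka}\cup\mathcal L_{ka+2\bar h}$. For large $a$
they are disjoint. Otherwise the piece between two junctions would have both
$f_+=o(a)$ and $f_-=o(a)$, contrary to \eqref{e:f}. For large $k$ this contradicts
the upper bound on the mass.
\end{proof}

The next proof counts the space-time locations available to a rare spike. This idea
appears, for directed polymers with the annealed normalization, in \citet{Junk}; see
also \citet{JL}.

\begin{proposition}\label{p:strong}
If $g(1)>0$, then $g(\theta)>0$ for all $\theta\in(0,1]$.
\end{proposition}

\begin{proof}
Let $\pi(t)=\PP[\sup_y\mathsf B(y)\ge e^t]$ and
$\theta_c=\inf_{t>0}(-t^{-1}\log\pi(t))$, so that $\pi(t)\le e^{-\theta_ct}$.

Let $\theta'>\theta_c$. There are $t_0$ and a finite box such that, with probability
$\pi_0>e^{-\theta't_0}$, the bridges in the box from $0$ to some $y$ have total weight
at least $e^{t_0}$. Choose such a $y$ of lowest level and try again from $y$. The
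trials are independent. For each $k$ we thus get an event $E$ of probability
$\pi_0^k$ on which $\mathsf B(y)\ge e^{kt_0}$ for some $y$ with $|y|=O(k)$. It depends
only on sites of positive level within distance $O(k)$. In particular
$\E\,\mathsf B(y)^{\theta'}$ is unbounded in $y$. So it suffices to prove $\theta_c=0$.

If $\theta_c>1$, then $\Sigma_a(1)=O(a^d)$. Letting $a\to\infty$ in \eqref{e:SL} and
using \eqref{e:shape}, we find $g(1)=0$, which is excluded.

Suppose that $0<\theta_c\le1$, and let $\theta_c/2<\theta<\theta_c$. By \eqref{e:SL},
$\sum_{|y|\le Cn}\E\,\mathsf B(y)^\theta\ge cn$. Values of $\log\mathsf B(y)$ below
$-(2d/\theta_c)\log n$ or above $C_\theta\log n$ contribute $O(1)$. So for large $n$
there is $u$ between these bounds with
\[
\sum_{|y|\le Cn}\PP[\mathsf B(y)\ge e^u]\ge e^{-\theta u}\,n/\log^2n .
\]
Take $t=kt_0=C'_\theta\log n+O(1)$, where $C'_\theta$ does not depend on $\theta'$
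and is so large that $u+t>0$ and $\PP[E]\le e^{-\theta_ct}\le n^{-C_\theta-2d-1}$.
Let $E_y$ be the translate of $E$ by $y$. It is independent of $\mathsf B(y)$. Restrict
$y$ to the best coset of a sublattice of spacing $O(\log n)$, on which the $E_y$ are
independent. Bonferroni's inequality for the events
$\{\mathsf B(y)\ge e^u\}\cap E_y$ gives
\[
1\ge e^{\theta_c(u+t)}\pi(u+t)\ge n^{1-o(1)}e^{(\theta_c-\theta)u-(\theta'-\theta_c)t}.
\]
This is false if first $\theta$ and then $\theta'$ is close to $\theta_c$.
\end{proof}

From now on we may assume that $g>0$ on $(0,1]$.

\section{Cells and favorable regions}\label{s:cell}

We need estimates that are uniform over large regions but lose no factor
$\log(\text{volume})$. Since nothing is known about the curvature of $\alpha$, the
regions are defined by $\alpha$ itself. For $0<\eps\le1$ let
\begin{gather*}
q_\eps(x)=\alpha(x)-(1-\eps)h\cdot x,\qquad\Delta_\eps(x)=-\E w_\eps(0,x),\\
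\|x\|_\eps=\min\{q_\eps(y)+q_\eps(y'):\ y-y'=x\}.
\end{gather*}
The function $\Delta_\eps$ is subadditive, and $\|\cdot\|_\eps$ is a norm. For
$\eps'\le\eps$,
\begin{equation}\label{e:norms}
\eps\alpha\le\|\cdot\|_\eps\le q_\eps\le\min(2\alpha,\Delta_\eps),\qquad
(\eps'/\eps)\|\cdot\|_\eps\le\|\cdot\|_{\eps'}\le2\|\cdot\|_\eps .
\end{equation}
There is a vector $\mathbf b$ with
\begin{equation}\label{e:b}
\eps\,h\cdot\mathbf b\ge1,\qquad
q_\eps(r\mathbf b+x)\le Cr\quad\text{whenever }\|x\|_\eps\le r .
\end{equation}
To see this, write an Auerbach basis of the norm as $y_i-y_i'$ with
$q_\eps(y_i)+q_\eps(y_i')=1$. Choose $x_*$ with $\alpha(x_*)=h\cdot x_*=1/\eps$. Then
$\mathbf b=(d+1)x_*+\sum_i(y_i+y_i')$ has both properties.

Let $T_j=A^{j+1}$ for a large constant $A\ge32$. Call
$1=\eps_0\ge\eps_1\ge\dots$ \emph{admissible} if $\eps_j\ge g(1/T_j)$ for all $j$.
The \emph{standard} sequence has equality for $j\ge1$. Put
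\[
\kappa_j=1+\log\frac{\eps_{j-1}}{\eps_j},\qquad K_0=1,\quad
K_j=\kappa_j+\tfrac12K_{j-1},\qquad H_j=T_jK_j .
\]
Note that $\log(1/\eps_j)\le2^jK_j$. Write $\|\cdot\|_j$ and $\mathbf b_j$ for the
norm and the vector at $\eps_j$. Fix $\eta_0\in(0,1/8]$ with
$2\eta_0\alpha\le\lambda|\cdot|/4$, and define
\begin{align*}
Y_j(r)&=\max\{-w(0,y):\ \|y-3r\mathbf b_j\|_j\le2r\},\\
U_j&=\sup_{x,y}\big(w_{\eps_j}(x,y)+\tfrac14\|y-x\|_j-\eta_0\|x\|_j\big).
\end{align*}
By reflection and path reversal, the law of $Y_j(r)$ is unchanged if $w(0,y)$ is
replaced by $w(-y,0)$.

\begin{proposition}\label{p:cell}
There are constants $A,c_0,C_0$ such that for all admissible sequences, $j\ge1$ and
$r\ge H_j$,
\[
[Y_j(r)]_{c_0/T_j}\le C_0r,\qquad[U_j]_{c_0/T_j}\le CH_j .
\]
\end{proposition}

The comparison of $\Delta_\eps$ with $q_\eps$ below is in the spirit of \citet{Ale},
and cutting a path into equal shares follows \citet{Bur}. We use the theorem of
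\citet{Alon}: if each of $k$ letters occurs in a word a multiple of $m$ times, then
the word can be cut in at most $k(m-1)$ places and dealt to $m$ players, so that all
receive the same number of each letter.

\begin{proof}
We prove the first bound by induction. For $j=0$ it follows from \eqref{e:basic}.
Let $j\ge1$, and drop the index $j$. Until $C_0$ is fixed, constants $C$ do not
depend on $C_0$ or $A$. By Lemma~\ref{l:amp} there is $c_0\le1$ such that, with
$\vartheta=c_0/T$,
\begin{equation}\label{e:two}
\big|[w_\eps(0,x)]_{\pm3\vartheta}+\Delta_\eps(x)\big|\le\tfrac12\Delta_\eps(x).
\end{equation}

\emph{Cells.} Let $\rho=H/C_0$. For $A\ge2C_0$ we have $\rho\ge H_{j-1}\ge A$.
Partition $\Z^d$ into cells of $\|\cdot\|_{j-1}$-radius at most $\rho$ around a
maximal $\rho$-separated set of centers. For a cell $D$, let $D^\pm$ be a lattice
point nearest to its center plus $\pm3\rho\mathbf b_{j-1}$. Let $\dist$ refer to
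$\|\cdot\|_j$. By \eqref{e:norms}, $\log|D|\le CH$, and at most
$(Ce^{\kappa}(1+u/\rho))^d$ cells are within distance $u$ of $D$. Hence
\begin{equation}\label{e:count}
T\log\sum_{D'}e^{-c\dist(D,D')/T}\le CH\log C_0 .
\end{equation}
The induction hypothesis at radius $\rho$ controls the passages from $D^-$ to all of
$D$, and from all of $D'$ to $D'^+$. Superadditivity, H\"older's inequality and
\eqref{e:two} therefore give
\begin{equation}\label{e:cc}
\Big[\max_{x\in D,\,y\in D'}w_\eps(x,y)\Big]_\vartheta
\le CH-\tfrac12\Delta_\eps(D'^+-D^-).
\end{equation}
Moreover $\Delta_\eps(D'^+-D^-)\ge\dist(D,D')-CH$. Once $C_0$ is fixed, summing
\eqref{e:cc} over $D,D'$ proves the bound on $U_j$.

\emph{Chains.} Suppose that for all $D,D'$ we have a sum $Z_{D,D'}$ of weights of
paths from $D$ to $D'$, with deterministic nonnegative coefficients. Suppose that
$[\log Z_{D,D'}]_\theta\le u-\frac18\dist(D,D')$ for some $\theta\in[\vartheta,1]$ and
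$u\ge0$. Let $Z^{[k]}$ be the sum over paths from $0$ made of $k$ disjoint blocks,
weighted as in the $Z_{D,D'}$, and $k+1$ links, weighted by $C(2d)^{-n}e^{-\lambda n/2}$.
Fix the cells of the ends of the blocks. A link from $D$ to $D'$ contributes at most
$Ce^{-c\dist(D,D')}$, the last link at most $C$, and Lemma~\ref{l:split} makes the
blocks independent. Summing over the cells with \eqref{e:count} gives
\begin{equation}\label{e:chain}
[\log Z^{[k]}]_\theta\le(k+1)(u+CH\log C_0).
\end{equation}

\emph{Equal shares.} Take a path from $0$ to $mx$. Append fewer than $m$ steps in
each direction, so that Alon's theorem applies to its word of steps. Every player
receives the displacement $x+O(1)$. Decompose the original path with $t_1$ the next
cut or the end of the path. There are at most $2dm$ blocks, and none is cut. For a
block from $D$ to $D'$ let $\tilde y=D'^+-D^-$, and let $n$ be the total length of
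the links.

At least half of the players have at most $4d$ blocks. For such a player, replacing
the displacements of the blocks by their $\tilde y$ changes the total by at most
$\rho'=C\rho$ in $\|\cdot\|_{j-1}$. Let $y_0$ be a lattice point nearest to
$3\rho'\mathbf b_{j-1}$. By the induction hypothesis at radius $\rho'$, the value of
$\Delta_\eps$ at $y_0$ minus this change is at most $CH$. Use subadditivity, and add
over these players:
\[
\tfrac m2\Delta_\eps(x+y_0)\le\sum_{\text{blocks}}\Delta_\eps(\tilde y)+Cn+CmH .
\]
Multiply the weight of the path by $\exp(c\,(\text{right side}-\text{left side}))\ge1$,
with $c$ small. Then \eqref{e:cc} and \eqref{e:chain} yield
\[
[w_\eps(0,mx)]_\vartheta\le-cm\Delta_\eps(x+y_0)+CmH\log C_0 .
\]
By Jensen's inequality and \eqref{e:shape}, the left side is at least
$-mq_\eps(x)-o(m)$. Thus
\[
\Delta_\eps(x+y_0)\le Cq_\eps(x)+CH\log C_0\qquad\text{for all }x .
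\]

\emph{Conclusion.} Let $D$ be a cell that meets the ball in the definition of
$Y_j(r)$. For large $C_0$ we have $\|D^--y_0-3r\mathbf b_j\|_j\le3r$. So
$\Delta_\eps(D^-)\le Cr\log C_0$ by \eqref{e:b}. Pass from $0$ to $D$ through $D^-$, and
use \eqref{e:two}, the induction hypothesis and a union bound over the cells. This
gives $[Y_j(r)]_\vartheta\le Cr\log C_0$, which is at most $C_0r$ for large $C_0$.
\end{proof}

For a finite set $Q$, let $X(Q)$ be the maximum of $0$ and of the $w^Q(x,y)$ with
$x,y\in Q$.

\begin{proposition}\label{p:spike}
There are constants $R$ and $\delta_0>0$ with the following properties. Take the
standard sequence, $r=RH_j$ and $Q=\{x\in\Z^d:\|x\|_j\le2r\}$.
\begin{enumerate}
\item[a)] $[X(Q)]_{k/T_j}\ge\delta_0kr$ whenever $1/\delta_0\le k\le T_j$.
\item[b)] For every large $L$ there is $C_L$ such that
$\PP[X(Q)\ge Lr]\ge e^{-C_LK_j}$ for all large $j$.
\end{enumerate}
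\end{proposition}

\begin{proof}
a) Suppose the bound fails for some $k$. Let $\theta=1/T$. Let $Z_{D,D'}$ be the total
weight, with drift $(1-\eps/2)h$, of the paths from $D$ to $D'$ that stay in the
translate of $Q$ by the center of $D$. Then $\log Z_{D,D'}$ is at most a copy of
$X(Q)+Cr$. Its mean is at most $CH-\frac12\dist(D,D')$, by the argument for
\eqref{e:cc} and $q_{\eps/2}\ge q_\eps/2$. Lemma~\ref{l:amp} with $\theta'=k\theta$
gives
\[
[\log Z_{D,D'}]_\theta\le CH+C\delta_0r-\tfrac14\dist(D,D').
\]
Decompose a path with $t_1$ the first time at $\|\cdot\|_j$-distance more than $r$
from the start of the block, or the end of the path. Each block is counted in its
$Z_{D,D'}$. Every block but the last satisfies $\dist(D,D')+Cn+CH\ge r$, where $n$ is
the length of the following link. Insert the corresponding exponential factors, as
above. By \eqref{e:chain}, the paths with $m$ blocks contribute at most
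\[
\exp\big(\theta\{C(m+1)(H+\delta_0r)-c(m-1)r\}\big)
\]
to $\E e^{\theta w_{\eps/2}(0,x)}$. For $R$ large and $\delta_0$ small this is summable
in $m$, uniformly in $x$. By \eqref{e:shape}, $g(\theta)\le\eps/2$. This is impossible,
since $g(\theta)=\eps>0$.

b) Split a set $Q'\subset Q$ by a level into a lower part $Q_-$ and an upper part $Q_+$.
Cut each path just before it first leaves $Q_-$ and just after it last leaves $Q_-$.
The middle piece has rise at most $2\bar h$. Hence
\[
X(Q')\le X(Q_-)+X(Q_+)+C\log|Q| .
\]
On a single level, $X$ vanishes. Let $t=Lr$; then $t\ge C\log|Q|$ for large $L$.

Reveal $Q$ level by level, and stop each time the part revealed since the last stop has
$X\ge t$. The number $m$ of stops is dominated by a geometric variable with ratio
$\PP[X(Q)\ge t]$, and $X(Q)\le2(m+1)t$. If this ratio were at most $\frac12e^{-2kt/T}$,
we would get $[X(Q)]_{k/T}\le3t$. For $k=4L/\delta_0$ this contradicts a). Finally,
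$t/T=LRK_j$.
\end{proof}

\section{Insertion of a slab}\label{s:ins}

In this section the weights are $W^{(s)}$ with $|s|$ small, and we suppress $s$. For
large $N$ let
\[
\zeta(x)=\log\sum_{y\in\mathcal L_N}e^{w(x,y)} .
\]
The \emph{polymer} $\gamma$ is a path from $0$ to $\mathcal L_N$, sampled proportionally
to its weight. Its length has an exponential tail beyond $C_*N$, uniformly in $V$, for
a large constant $C_*$. We ignore longer paths, so that all points in play lie in the
box $\{|x|\le3C_*N\}$.

With probability at least $1-N^{-3}$, for all $x,y$ in the box,
\begin{equation}\label{e:apriori}
w(x,y)\le C\sqrt{|y-x|\log N}+C\log N,\qquad|\zeta(0)|\le C\sqrt{N\log N}.
\end{equation}
Indeed, Lemma~\ref{l:amp} with $\theta'=1$ gives
$|[X]_\theta-\E X|\le C|\theta|\operatorname{osc}X$ for $|\theta|\le c$. The oscillations
of $w(x,y)$ and $\zeta(0)$ are $O(|y-x|+1)$ and $O(N)$, and $\E w(x,y)\le0$. For
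$\theta=\sqrt{\log N/N}$, \eqref{e:SL} gives $[\zeta(0)]_\theta\ge-C\theta^{-1}\log N$.
Chernoff's bound and a union bound complete the argument.

Call $B\ge\log N$ a \emph{bound} if, with probability at least $1-N^{-3}$, we have
$w\le B$ on the box and $\zeta(0)\ge-B$. Thus $C\sqrt{N\log N}$ is always a bound.

Let $a$ be uniform on $[0,N]$ and independent of $(V,\gamma)$. Let $p$ be the first
point of $\gamma$ at a level $\ge a$. Let $p'$ be the point that follows its last visit
to a level $<a$.

\begin{lemma}\label{l:cut}
Let $B$ be a bound and $t\ge C\log N$. With probability at least $1-C(\log N/t+B/N)$,
the polymer does not cross the levels $[a,a+t]$ downward, and $|p-p'|<t$. Moreover,
\[
\E|p-p'|\le C\log N\,\log(2B/\log N)+CB^2/N .
\]
\end{lemma}

\begin{proof}
Call a piece of path wasteful if its rise is at most $\bar h$ and its ends are at
distance at least $t/(1+\bar h)$. By \eqref{e:apriori}, the paths with $k\ge1$
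non-overlapping wasteful pieces have total weight at most
\[
\exp\big(Ck\log N+C\sqrt{kN\log N}-ckt\big).
\]
Compare this with $\zeta(0)\ge-B$. Outside an event of probability $O(N^{-3})$, the
polymer has at most $C(N\log N/t^2+B/t)$ such pieces.

Now let $a$ run through a grid of spacing $t$. Downward crossings of non-adjacent grid
intervals are non-overlapping wasteful pieces. So are the pieces from $p$ to $p'$ at
those $a$ with $|p-p'|\ge t$ and no downward crossing of $[a,a+t]$. Averaging over the
offset of the grid gives the first claim.

For $t\ge CB$, a single wasteful piece is already improbable, since $w\le B$.
Integrating the tail estimate up to $CB$ gives the second claim.
\end{proof}

Take $j,r,Q$ as in Proposition~\ref{p:spike}. Let $z_1$ be a lattice point nearest to
$30r\mathbf b_j$, and put
\[
z=4z_1,\qquad\ell_1=h\cdot z_1,\qquad\ell=4\ell_1,\qquad Q_i=iz_1+Q\quad(i=1,3).
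\]
Then $\ell\asymp r/\eps_j$, the diameter of $Q$ is $O(\ell)$, and the levels in $Q_i$ are
within $\ell_1/10$ of $i\ell_1$. Let $\eta$ be an independent copy of $V$, and define
\[
V^*_x=\begin{cases}V_x,&h\cdot x<a,\\ \eta_{x-p},&a\le h\cdot x<a+\ell,\\
V_{x-z},&h\cdot x\ge a+\ell.\end{cases}
\]
Given $a$, the field $V^*$ has law $\PP$. We write $w^*$ and $\zeta^*$ for the quantities
in $V^*$, with target $\mathcal L_{N+\ell}$.

Let $e^u$ be the weight of the paths from $0$ to $p$ that stay below the level $a$ until
their last step, with $V_p$ omitted. Let $e^v$ be the weight of the paths from $p'$ to
$\mathcal L_N$ that stay at levels $\ge a$. Both families of paths are still available
in $V^*$, the second after translation by $z$.

\begin{lemma}\label{l:ins}
Suppose that $|s|\le\ell^{-2}$, and that $\log N$, $\E|p-p'|$ and
$\E\zeta^*(0)-\E\zeta(0)$ are at most $r$. For large $j$ there is a random variable
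$\Xi\ge r+4\log|Q|$ with $\E\Xi\le Cr$ such that, for all $x,y\in p+(Q_1\cup Q_3)$,
\begin{gather*}
|\zeta(0)-u-v|\le\Xi,\qquad\zeta^*(0)\le u+v+\Xi,\\
w^*(p,x)\ge-\Xi,\qquad w^*(x,p'+z)\ge-\Xi,\\
w^*(0,x)\le u+\Xi,\qquad\zeta^*(x)\le v+\Xi,\qquad w^*(x,y)\le\Xi .
\end{gather*}
In addition, $w^*(x,y)\ge-\Xi$ if $x\in p+Q_1$ and $y\in p+Q_3$.
\end{lemma}

\begin{proof}
We first remove the perturbation. For two points at distance $O(\ell)$, the logarithm of
$\sum We^{\beta\phi_s}$ over the paths joining them is convex in $\beta$, and is $O(\ell)$
for $|\beta|\le c/|s|$. So passing from $W$ to $W^{(s)}$ changes $w$ by at most one. The
same is true for paths confined to a thick slab.

Consider the pairs $(y,y')$ in $\{0\}\times Q_1$, $Q_1\times\{2z_1\}$,
$\{2z_1\}\times Q_3$ and $Q_3\times\{z\}$. Let $Y$ be the maximum of $-w(y,y')$ over them,
and $U=U_j^+$, both in the field $\eta$. By Proposition~\ref{p:cell}, $\E(Y+U)\le Cr$.

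Let $D=\{0\le h\cdot x<\ell-\bar h\}$. A path from $y$ to $y'$ consists of a piece in $D$,
preceded and followed by pieces of bounded rise. So there are $x,x'\in D$ such that, with
$m=|x-y|+|x'-y'|$,
\[
-Y\le w^D(x,x')-\lambda m/2+C,\qquad w^D(x,x')\le U+Cr+\lambda m/4 .
\]
Hence $m\le C(Y+U+r)$. Since $p+D$ lies in the inserted slab, \eqref{e:basic} gives
$w^*(p+y,p+y')\ge-C(Y+U+r)$. Adding a passage from $p+z$ to $p'+z$, we obtain all the
lower bounds on $w^*$, with the error $\Xi_0=C(Y+U+r+|p-p'|)$.

Given $V$ and $a$, the probability of the pair $(p,p')$ is at most $Ce^{u+v-\zeta(0)}$, and
its entropy is $O(\log N)$. Also $\zeta(0)\ge u+v-\Xi_0$. Thus $\E|\zeta(0)-u-v|\le Cr$.
The variable $\zeta^*(0)-u-v$ is at least $-C\Xi_0$, and by hypothesis its mean is at most
$Cr$. So its positive part has mean $O(r)$. The upper bounds in the third line follow from
$w^*(0,x)+w^*(x,y)+\zeta^*(y)\le\zeta^*(0)$ and the lower bounds.
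\end{proof}

We shall replace $\eta$ by a field $\eta'\le\eta$ that differs from it only in
$Q_1\cup Q_3$. The resulting quantities are denoted by $V'$, $w'$ and $\zeta'$. The lower
bounds of Lemma~\ref{l:ins} persist in $V'$. The upper bounds persist for paths that meet
$p+(Q_1\cup Q_3)$ only at their ends, up to an additive constant.

\section{Regular scales}\label{s:scale}

By Proposition~\ref{p:spike}, a favorable region costs $O(K_j)$ in logarithmic
probability. We now show that this cost is bounded along a subsequence.

\begin{proposition}\label{p:reg}
For the standard sequence, $\liminf_{j\to\infty}K_j<\infty$.
\end{proposition}

If this failed, the polymer would have a long range of scales with small fluctuations. We
plant a favorable region at a random level, and recover so many digits of that level from
the environment that the information exceeds the cost of the planting.

\begin{proof}
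Suppose that $K_j\to\infty$. Let $j$ tend to infinity along indices with $K_i\ge K_j$ for
all $i\ge j$. Throughout, $s=0$.

\emph{Parameters.} Put $t=Lr$, where $L$ is so large that the bound on $\E\Xi$ in
Lemma~\ref{l:ins} implies $\PP[\Xi>t/100]\le0.01$. Take $C_L$ from
Proposition~\ref{p:spike} and an integer $m\ge16C_L$. Since
$\kappa_{j+1}+\dots+\kappa_{j+m}\ge mK_j/2$, we have
\[
\eps_{j+m}\le\hat\eps:=\eps_je^{-4C_LK_j}.
\]
Apply Proposition~\ref{p:cell} to the admissible sequence $\max(\eps_i,\hat\eps)$ at the
index $j+m$, and mark its quantities by hats. Then $H_j\le\hat H=O(H_j)$. Let
$N_0=3\hat H\,h\cdot\hat{\mathbf b}$. For $N_0\le N\le2N_0$,
\[
\log(N/\ell)=4C_LK_j+O(1),\qquad\log N=O(2^jK_j),\qquad\E|\zeta(0)|=O(H_j),
\]
and a constant multiple $B$ of $T_j\log N$ is a bound. By \eqref{e:gupper},
$\ell\ge cT_j^2K_j\gg B$. Lemma~\ref{l:cut} gives $\E|p-p'|=o(r)$. By telescoping, we can
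choose $N$ with $\E\zeta^*(0)-\E\zeta(0)\le r$. So Lemma~\ref{l:ins} applies.

\emph{Planting.} Let $\eta'$ have the law $\PP$ conditioned on $X(Q_1)\ge t$. By Harris'
inequality it can be coupled with $\eta$ as required. Given $a$, the law of $V'$ has
density at most $e^{C_LK_j}$ with respect to $\PP$. Hence the mutual information satisfies
\begin{equation}\label{e:info}
\mathcal I(a;V')\le C_LK_j .
\end{equation}
We work on the event $\Xi\le t/100$, on which $w'(p,p'+z)\ge t-3\Xi$.

The density is at most $N$, so with probability $1-o(1)$ we have $w,w^*,w'\le B$ on the
box. In all three fields, paths that drop by $\ell$ levels then have total weight at most
$e^{-\ell/2}$. Consequently $e^w$, $e^{w^*}$ and $e^{w'}$ agree within $e^{-\ell/2}$ for
points at levels $\le a-\ell$. After translation by $z$, they also agree for points at
levels $\ge a+\ell$. All values compared below are at least $-O(B)$, so these errors are
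negligible.

A union bound over the points involved shows that, with probability $1-o(1)$,
\begin{align}
w(0,x)+\zeta(x)&\ge\zeta(0)-r&&\text{for all $x$ on $\gamma$},\label{e:t1}\\
w(0,x)+w'(x,p)+v&\ge\zeta(0)-r&&\text{for all $x$ before $p$},\label{e:t2}\\
u+w'(p'+z,x+z)&\ge w(0,x)-r&&\text{for all $x$ after $p'$}.\label{e:t3}
\end{align}
Indeed, in each case the polymer probability of the configuration of points is at most
$C\exp(\text{left side}-\text{right side}-r)$, and $r\gg\log N$.

\emph{Heights.} Let $x_l$ be the first point of $\gamma$ at a level $\ge l$. For an interval
$I\subset[0,N]$, define
\[
\Theta(I)=\max\{w(0,x_l)+w(x_l,y):\ l\in I,\ h\cdot y\le\max I+\bar h\}.
\]
This increases with $I$. We have $\Theta(I)\le\hat U+O(H_j)$, and, in the norm at $\hat\eps$,
\[
w(0,x_l)\le\hat U+O(H_j)-\tfrac14\|x_l\|,\qquad\zeta(x_l)\le\hat U+O(H_j)+\tfrac18\|x_l\| .
\]
With \eqref{e:t1}, this bounds $\|x_l\|$, and then $w(0,x_l)$ from below. So there is a
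constant multiple $B'\ge t$ of $t$ such that, with probability at least $0.98$,
$|\zeta(0)|\le B'$ and $|\Theta(I)|\le B'$ for all $I$.

Let $b$ be a large fixed integer, and $J=\lfloor\log_b(N/2\ell)\rfloor$. Subdivide $[0,N]$
repeatedly into $b$ equal parts, $J$ times. At a given stage, let $I$ be the interval that
contains $a$. Let $I_k=[l_k,l_{k+1}]$, $0\le k<b$, be its parts, and let $a\in I_i$. The
average of $\Theta$ over the intervals of a stage decreases from stage to stage, by at most
$2B'$ in total. Therefore, on average over the stages,
\begin{equation}\label{e:flat}
1\le i\le b-4\quad\text{and}\quad\Theta(I)\le\Theta(I_{i+2})+t/2
\end{equation}
fail, on the preceding event, with probability at most $4/b+4B'/(tJ)$.

\emph{Recovering a digit.} For a threshold $\Gamma$, define from $V'$ and $I$ alone
\begin{gather*}
\mathcal N=\{x\in\mathcal L_{l_0}:\ w'(0,x)+\zeta'(x)\ge\Gamma\},\\
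\mathcal A_k=\inf_{x\in\mathcal N}\ \max\{w'(0,x)+w'(x,y):\ h\cdot y\le l_k+\bar h\}.
\end{gather*}
Put $k$ on a list if $\mathcal A_{k-1}\le\Gamma'<\mathcal A_{k+4}$ for some
$\Gamma,\Gamma'\in\frac t{100}\Z\cap[-2B',2B']$. As $\mathcal A_k$ is nondecreasing in $k$,
the list has at most $M'=5(400B'/t+1)^2$ members. We claim that it contains $i$ when
\eqref{e:flat} and the preceding events hold.

Choose $\Gamma$ between $\zeta(0)+0.9t$ and $\zeta(0)+0.91t$. By \eqref{e:t2} and the
planting,
\[
w'(0,x_{l_0})+\zeta'(x_{l_0})\ge\zeta(0)+t-5\Xi\ge\Gamma .
\]
So $x_{l_0}\in\mathcal N$, and hence $\mathcal A_{i-1}\le\Theta(I)+2$.

Next let $x$ be any point of $\mathcal N$. We have
$w'(0,x)+\zeta^*(x)\le\zeta^*(0)+1<\Gamma-1$. So at least half of the weight in $\zeta'(x)$
comes from paths that visit $p+Q_1$. Splitting at the last visit, we find $x'\in p+Q_1$ with
$\zeta'(x)\le w'(x,x')+v+2\Xi$. Since $w'(x',p'+z)\ge-\Xi$,
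\[
w'(0,x)+w'(x,p'+z)\ge\Gamma-v-3\Xi\ge u+0.9t-4\Xi .
\]
Let $l$ and $y$ attain $\Theta(I_{i+2})$. Continue from $p'+z$ to $x_l+z$, using
\eqref{e:t3}, and from there to $y+z$, whose level is at most $l_{i+4}$. This shows that
\[
\mathcal A_{i+4}\ge\Theta(I_{i+2})+0.8t\ge\Theta(I)+0.3t .
\]
A suitable $\Gamma'$ therefore exists, and the claim follows.

Take $b\ge\max(100,(2M')^4)$. On average over the stages, the list misses $i$ with
probability at most $1/4$. By Fano's inequality, the conditional entropy of a digit, given
$V'$ and the earlier digits, is on average at most $\log(2M')+\frac14\log b\le\frac12\log b$.
Hence
\[
\mathcal I(a;V')\ge\tfrac12J\log b=2C_LK_j-O(1),
\]
which contradicts \eqref{e:info}.
\end{proof}

\section{Absence of phase coexistence}\label{s:final}

We first prove Theorem~\ref{t:main}. Suppose that $\mu_-<\mu_+$. By
Propositions~\ref{p:weak}, \ref{p:strong} and \ref{p:reg}, we can let $j\to\infty$ along
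indices with $K_j$ bounded. Then $\log\ell=O(2^j)$, and so $r\gg\log^4\ell$.

We use the two perturbations $s=\pm\ell^{-2}$. For each of them, \eqref{e:apriori} and
telescoping give $N\in[\ell^6,2\ell^6]$ with $\E\zeta^*(0)-\E\zeta(0)\le1$.
Lemma~\ref{l:cut} gives $\E|p-p'|=O(\log^2\ell)$. So Lemma~\ref{l:ins} applies to both.

\begin{lemma}\label{l:pure}
Sample a polymer from $0$ to $\mathcal L_{N+\ell}$ in $V^*$, with $s=\pm\ell^{-2}$. With
probability $1-o(1)$ it has the following properties.
\begin{enumerate}
\item[1)] It crosses downward none of the $400$ equal parts of $[a,a+\ell]$.
\item[2)] It has no loop longer than $\log^2N$.
\item[3)] At most $\ell^{3/2}$ steps separate its first passages of $a$ and $a+\ell$.
\item[4)] For all $l\in[a,a+\bar h]$, the piece between its first passages of $l+1.5\ell_1$
and $l+2.5\ell_1$ satisfies $|f_\pm|\le(\mu_+-\mu_-)\ell_1/(3\bar h)$.
\end{enumerate}
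\end{lemma}

\begin{proof}
Recall that $V^*$ is independent of $a$. Lemma~\ref{l:cut} gives 1). Erasing a loop gives 2),
because loops longer than $n$ at a given point have total weight at most $Ce^{-cn}$. The
polymer has length $O(N)$, so the mean time between the passages of two levels near $a$ is
proportional to their distance at most. This gives 3).

For 4), take $s>0$; the other case follows by changing the sign of $F$. Cut the path at its
first passages of a grid of levels with spacing $\ell_1$, into pieces $\gamma^i$. Fix a small
$s_0>0$. By \eqref{e:apriori} for $s$ and $s_0$, with probability $1-o(1)$,
\[
\sum_\gamma\prod_i\max\big(W^{(s)}(\gamma^i),W^{(s_0)}(\gamma^i)\big)\le e^{o(N)},
\]
while the partition function is at least $e^{-o(N)}$. So the polymer typically has
$\sum_i(\phi_{s_0}-\phi_s)(\gamma^i)^+=o(N)$. By \eqref{e:f},
\[
\sum_if_+(\gamma^i)^+\le C\delta(s_0)N+o(N).
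\]
In the other direction, compare the partition functions at $0$ and at $s$. By
\eqref{e:apriori} and Markov's inequality, typically $\phi_s(\gamma)\ge-C\sqrt{N\log N}$. Hence
$f_+(\gamma)\ge\phi_s(\gamma)/s\ge-o(N)$.

Since $s_0$ was arbitrary, $\sum_i|f_+(\gamma^i)|=o(N)$ in probability, uniformly in the offset
of the grid. Averaging over $a$, the piece in 4) with $l=a$ has $f_+=o(\ell)$ in probability.
Varying $l$ within $[a,a+\bar h]$ moves its end times by $O(1)$ in mean.
\end{proof}

\emph{A common slab.} For $i=1,3$, let $D_i=\{|h\cdot x-i\ell_1|\le\ell_1/5\}$. With the
unperturbed weights in the field $\eta$, put
\[
X_i=\log\sum_{x,y\in Q_i}e^{w^{D_i}(x,y)},\qquad
\psi_i(\vartheta)=\vartheta^{-1}\log\E[e^{\vartheta X_i}\,|\,\mathcal G],
\]
where $\mathcal G$ is generated by $\eta$ outside $Q_1\cup Q_3$. Then $X_i\ge X(Q_i)-C$. We also
have
\begin{equation}\label{e:mom}
\E e^{kX_i/T_j}=O(1)\qquad\text{for every fixed }k .
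\end{equation}
To see this, bound $X_i$ by $U_{j-m}+O(r)$ for a fixed $m$ with $c_0A^m\ge k$. This is possible
because $\eps_{j-m}/\eps_j$, like $r/T_j$, stays bounded.

Choose $L$ so that $\PP[\Xi>Lr]\le0.01$ for both signs, and let $L'=100(L+M)$. By
\eqref{e:mom}, $\psi_i(1/T_j)=O(r)$ with probability at least $0.99$. By
Proposition~\ref{p:spike}~a), $\psi_i(k/T_j)\ge\delta_0kr-C$ for every large fixed $k$. So there
is a fixed $k_0$ such that, with probability at least $0.99$, some $\mathcal G$-measurable
$\vartheta_i\in\{2^k/T_j:1\le k\le k_0\}$ satisfies
\begin{equation}\label{e:gap}
\psi_i(\vartheta_i)-\psi_i(\vartheta_i/2)\ge L'r .
\end{equation}
Otherwise put $\vartheta_i=0$. We may assume $L\ge1$.

Given $\mathcal G$, sample $\eta'$ with density proportional to
$e^{\vartheta_1X_1+\vartheta_3X_3}$. By Harris' inequality we can arrange $\eta'\le\eta$. From
now on $X_i$ is evaluated in $\eta'$. By \eqref{e:gap} and Markov's inequality, $X_i\ge20Lr$
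with probability at least $0.98$.

Take independent triples $(a^\pm,V^\pm,\gamma^\pm)$ for the two signs, and insert the same field
$\eta'$ into both, at the points $p^\pm$. Sample polymers $\pi^\pm$ independently in the two new
environments. By \eqref{e:mom}, the density of $\eta'$ is bounded in $L^2$. So both polymers
still satisfy 1)--4) with probability $1-o(1)$. We translate $\pi^\pm$ by $-p^\pm$, so that they
see the same potential at the levels in $[0,\ell-\bar h)$.

\emph{Both polymers use both regions.} Under 1), all visits to $Q_1$ precede those to $Q_3$. The
piece between the first and the last visit to $Q_i$, from $x_i$ to $y_i$ say, stays in $D_i$.
Suppose that $\Xi\le Lr$ and $X_1,X_3\ge20Lr$. By Lemma~\ref{l:ins}, the total weight of all
paths is at least
\[
c\exp(u+v+X_1+X_3-4\Xi).
\]
Consider the paths satisfying 1) that, for some $i$, miss $Q_i$ or have
$w^{D_i}(x_i,y_i)<X_i-20Lr$. By the same lemma, their total weight is at most
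\[
C\exp(u+v+X_1+X_3+4\Xi-20Lr).
\]
Their probability is therefore $o(1)$.

\emph{The polymers meet.} Let $Z^{(2)}_i$ be the sum of
$e^{-M\,\mathrm{ov}}W(\gamma^1)W(\gamma^2)$ over pairs of paths in $D_i$ with all ends in $Q_i$,
where $\mathrm{ov}$ is counted in $Q_i$. For pieces of length at most $\ell^{3/2}$, the weights
$W^{(s)}$ and $W$ agree up to a factor $1+o(1)$. Condition on the parts of $\pi^\pm$ outside their
pieces in $D_i$. The probability that these pieces have the properties just obtained, but
$\mathrm{ov}\le r$, is at most
\[
\min\big(1,\;Ce^{(40L+M)r}Z^{(2)}_ie^{-2X_i}\big).
\]
Bound this minimum by the $\vartheta_i/2$-th power of its second entry, and average over $\eta'$
given $\mathcal G$. By Lemma~\ref{l:split} and \eqref{e:gap}, the result is at most
\[
C\exp\big(\vartheta_i\{(20L+M/2)r+\psi_i(\vartheta_i/2)-\psi_i(\vartheta_i)\}\big)
\le Ce^{-80\vartheta_ir},
\]
where the constant in front is $1+o(1)$, being a power with exponent $\vartheta_i/2\to0$. Since
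$\vartheta_ir\ge1$, this is less than $0.01$.

Let $n_i$ be the number of pairs of times $(m,n)$ with $\pi^+_m=\pi^-_n\in Q_i$. Then
$n_i\ge\mathrm{ov}/2$. So with probability at least $1/2$, both polymers satisfy 1)--4) and
$n_1,n_3\ge r/2$. Call this event $\mathcal E$.

\emph{The exchange.} Fix the environments and a pair of paths in $\mathcal E$. Choose one of its
$n_1$ meetings in $Q_1$ and one of its $n_3$ meetings in $Q_3$, uniformly. Exchange the pieces of
the two paths between these meetings. By 1) and 3), the pieces lie in the common part of the
environments and have length at most $\ell^{3/2}$. So the product of the two weights changes by a
factor $1+o(1)$.

The exchange is undone by the same operation, once the two meetings are specified. An additional
meeting of the new paths comes from a loop of one old path that contains an exchange time. By 2)
there are $O(\log^4\ell)=o(r)$ of these. So the new pair has at most $2n_i$ meetings in $Q_i$. It
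follows that every pair of paths receives at most $4+o(1)$ times its own weight.

By 1), the new $+$ path contains the piece of $\pi^-$ between the first passages of the levels
$1.5\ell_1$ and $2.5\ell_1$, and this piece joins its own first passages of these levels. Its length
is at least $\ell_1/\bar h-1$, and it satisfies 4) for $f_-$. By \eqref{e:f}, it violates 4) for
$f_+$. Hence
\[
\tfrac12\le\PP[\mathcal E]\le5\,\PP[\pi^+\text{ violates 4)}]=o(1).
\]
This contradiction proves Theorem~\ref{t:main}.\qed

\begin{proof}[Proof of Theorem~\ref{t:lln}]
With $\varphi=0$, Theorem~\ref{t:main} gives all partial derivatives of the convex function
$\Lambda$ at ballistic drifts. So $\Lambda$ is $C^1$ there. Its gradient does not vanish, since
$\Lambda(h)>0=\Lambda(0)$. The convergence in ii) holds for all drifts at once. The exponential
Chebyshev inequality at $h\pm se_i$, with $s$ small, now gives a). Part b) follows in the same way
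from Theorem~\ref{t:main} with $e=0$, using rational $s$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:norm}]
By ii), the dual unit ball of $\alpha_\lambda$ is $\{\Lambda\le\lambda\}$. By
Theorem~\ref{t:lln}, it has a unique normal at each boundary point. This is equivalent to a).

For b), choose $h$ with $\Lambda(h)=\lambda$ and $h\cdot x=\alpha_\lambda(x)$. Let $\tau$ be a
supergradient of $\alpha_\cdot(x)$ at $\lambda$. For all $h'$,
\[
h'\cdot x\le\alpha_{\Lambda(h')}(x)\le h\cdot x+\tau\big(\Lambda(h')-\Lambda(h)\big).
\]
Thus $x=\tau\nabla\Lambda(h)$, and $\tau$ is unique. The statement on $H(x_k)$ follows from i) at
rational masses on either side of $\lambda$, at $\lambda$ itself, and the exponential Chebyshev
inequality.
\end{proof}

\end{document}
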